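\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\MM}{\mathsf M}
\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\D}{\mathcal D}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\cell}[1]{\MM\langle #1\rangle}
\DeclareMathOperator{\NSym}{NSym}
\DeclareMathOperator{\NAlg}{NAlg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\re}{re}
\DeclareMathOperator{\cd}{cd}
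\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{\bf Generators and relations for unstable operations\\ in motivic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a prime $\ell$ and a base that is essentially smooth over a field in which $\ell$ is invertible. We prove that every operation on mod $\ell$ motivic cohomology, with no stability or additivity assumption, is a sum of power operations, and we give it a normal form in terms of configuration spaces. We also prove that $P^0=1$ is the only relation: the cochains of a motivic Eilenberg--Mac Lane space form the free normed algebra on one class modulo this relation. For $\ell=2$ and a base with real points, the second statement holds on slices but can fail on the nose. These results extend the theorem of Voevodsky and Hoyois--Kelly--{\O}stv{\ae}r on bistable operations, and they yield a motivic form of Mandell's theorem.
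\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Hoyois, Kelly and {\O}stv{\ae}r \cite[Theorem 1.1]{HKO}, extending work of Voevodsky \cite{VEM} in characteristic zero, proved that the bistable operations in mod $\ell$ motivic cohomology are generated by the Steenrod operations and have the admissible monomials as a basis. The purpose of this paper is to remove the hypothesis of bistability. We give generators, a normal form, and relations for all operations, over the same bases.

Let $S$ be essentially smooth over a field, let $\ell$ be a prime invertible on $S$, and put $\F=\Z/\ell$ and $\MM=\MM\Z/\ell$. An \emph{operation} on $H^{p,q}=H^{p,q}(-,\F)$ is a natural transformation $H^{p,q}\to H^{r,s}$ of set-valued functors on motivic spaces over $S$. The operations form the cohomology ring of the Eilenberg--Mac Lane space $K_{p,q}=K(\F(q),p)$. This ring is the homotopy of the function spectrum $C(K_{p,q})$ of maps from $K_{p,q}$ to $\MM$. We assume $p,q\geq1$, since otherwise $K_{p,q}$ is a constant space or a finite \'etale scheme.

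Suppose first that $p\geq q$, and put $x=\Sigma^{-p,-q}\MM$. The spectrum $C(K_{p,q})$ is a normed $\MM$-algebra in the sense of Bachmann--Hoyois \cite{BH}. The fundamental class therefore extends to a map
\[
\NSym(x)=\bigoplus_{n\geq0}D_n(x)\longrightarrow C(K_{p,q})
\]
from the free normed algebra, where $D_n$ is the $n$th motivic extended power. The operations coming from $D_n(x)$ are the \emph{power operations} of arity $n$. Examples are the $n$th cup power and, for $n=\ell$, Voevodsky's $\beta^\epsilon P^i$. In particular there is a universal operation $P^0\colon x\to D_\ell(x)$.

Let $\Delta\subset(S^{p,q})^{\wedge n}$ be the locus where at least $\ell$ coordinates coincide. Taking reduced cochains and motivic homotopy orbits gives a map
\[
J_n=\tilde C\big((S^{p,q})^{\wedge n}/\Delta\big)_{h\Sigma_n}\longrightarrow D_n(x).
\]
If $p<q$, we use the objects belonging to the bidegree $(p,p)$, twisted by the Artin motive $\chi=\mu_\ell^{\otimes(p-q)}$. Thus $x=\chi\otimes\Sigma^{-p,-p}\MM$, and $J_n$ is tensored with $\chi^{\otimes n}$; see \S\ref{sub:main}.

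\begin{theorem}\label{thm:main}
Let $S$ be Noetherian, finite-dimensional, and essentially smooth over a field. Let $\ell$ be a prime invertible on $S$, and let $p,q\geq1$.
\begin{enumerate}
\item The composite
\[
\bigoplus_{n\geq0}J_n\longrightarrow\NSym(x)\longrightarrow C(K_{p,q})
\]
is an equivalence of $\MM$-modules. Hence every operation on $H^{p,q}$ is a finite sum of power operations, and it has exactly one such expression with coefficients in the homotopy of the $J_n$.
\item The square of normed $\MM$-algebras
\begin{equation}\label{eq:square}
\begin{CD}
\NSym(x) @>{1-P^0}>> \NSym(x)\\
@VVV @VVV\\
\MM @>>> C(K_{p,q})
\end{CD}
\end{equation}
is a pushout if $\ell$ is odd, or if no residue field of $S$ is formally real. In every case, the cofiber of the map from the pushout to $C(K_{p,q})$ is $n$-effective for all $n$.
\end{enumerate}
\end{theorem}

No roots of unity are assumed. The condition in (2) cannot be dropped (Proposition~\ref{prop:real}), and neither can the invertibility of $\ell$ (Remark~\ref{rem:char}). Part (1) identifies the operations with the homotopy of explicit geometric objects. We do not give a closed formula for these homotopy groups when $p<2q$.

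The stable problem has recently been settled by Bachmann and Hopkins. They determine motives of Eilenberg--Mac Lane spaces at the characteristic, starting from $K(\Z_{(\ell)}(n),2n)$, and deduce the structure of $\MM\wedge\MM$ over every scheme \cite[Theorem 7.1]{BHop}. Away from the characteristic, Voevodsky expressed the motive of $K_{p,q}$, for $p\geq q$, as a sum of symmetric powers, and showed that it is a sum of Tate motives for $p\geq2q$ \cite{VEM}. We use these results, as extended to positive characteristic in \cite[\S3]{HKO}. Guillou and Weibel classified the operations for $q=1$ and for $p=1$, and proposed a general classification \cite{GW}. Power operations on normed algebras were developed by Bachmann, Elmanto and Heller \cite{BEH1,BEH2}. Part (2) is modelled on Mandell's presentation of the cochains of $K(\F,p)$ as an $E_\infty$-algebra \cite{Man}, which we also use. The modules $J_n$ are suggested by the classical relation between truncated symmetric products and configuration spaces; see \cite{BCM}.

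For $p\geq2q$, the cohomology of $K_{p,q}$ over an algebraically closed field embeds in \'etale cohomology, and one can compute there. Two difficulties arise in the remaining bidegrees.
\begin{enumerate}
\item[(a)] Voevodsky's splitting into Tate motives is not available, so there is no basis to lift from an algebraic closure.
\item[(b)] The spaces $K_{p,q}$ for varying $p$ are related by bar constructions, which do not preserve surjectivity on homotopy groups.
\end{enumerate}
Bar constructions do preserve and detect equivalences. This is the reason for introducing $J_n$: it turns generation by power operations into the assertion that a certain map is an equivalence, which can be checked for $p=2q$.

Section~\ref{sec:background} concerns cellular modules and extended powers. In \S\ref{sec:main} we prove Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:key}, which is proved in \S\ref{sec:key}. In \S\ref{sec:app} we deduce that normed cochains determine all maps into a finite tower of Eilenberg--Mac Lane spaces, and we examine the real numbers.

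\section{Background}\label{sec:background}

From now on $k$ is a perfect field in which $\ell$ is invertible. Limits, colimits and tensor products are taken in the $\infty$-categorical sense.

\subsection{Cellular modules}

For a $k$-scheme $T$, let $\D(T)$ be the category of modules over the pullback of $\MM$ to $T$. The category $\D(k)$ is Voevodsky's category of motives with coefficients in $\F$ \cite{RO}, \cite[Theorem 5.8]{HKO}. For a presheaf of spaces $Y$ on $\Sm_T$, put $M(Y)=\MM\wedge Y_+$ and $C(Y)=M(Y)^\vee$. A tilde denotes the reduced versions.

For $z\colon Z\to T$ separated of finite type, put $C(Z)=z_*z^*\MM$ and $C_c(Z)=z_!z^*\MM$. We use the six operations and the following facts from \cite[Chapter 5]{Kelly} and \cite{CD}. Universal homeomorphisms induce equivalences on $\D(-)$. Over $k$, the modules $C(Z)$ and $C_c(Z)$ are compact, and $C(Z)$ is dual to the motive $M(Z)$ defined by finite correspondences. The latter is compact and satisfies the K\"unneth formula.

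We call $\cell{n,w}=\Sigma^{-n,-w}\MM$ a \emph{cell of degree $n$ and weight $w$}, and we write $E^{n,w}=[\cell{n,w},E]$. Thus $C(Y)^{**}=H^{**}(Y)$. A module is \emph{cellular} if it lies in the localizing subcategory generated by the cells, and \emph{finite} if it is also compact. Over $k$ we have
\begin{equation}\label{eq:vanish}
[\cell{n,w},\cell{n',w'}]=0\quad\text{if $w<w'$, or if $w=w'$ and $n\neq n'$.}
\end{equation}
The slice filtration of a cellular module $E$ is therefore an exhaustive increasing filtration $E_{\leq w}=f_{-w}E$, where $E_{\leq w}$ is built from cells of weight at most $w$, and
\[
E_{\leq w}/E_{\leq w-1}\simeq\bigoplus_n\bar E^{n,w}\otimes\cell{n,w}
\]
for certain $\F$-vector spaces $\bar E^{n,w}$. The functor $E\mapsto\bar E$ is homological, preserves sums and tensor products, and is unchanged by field extensions. We say that $E$ \emph{has weights $\geq w$} if $E_{\leq w-1}=0$.

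Suppose $\mu_\ell\subset k$, and let $\tau\in H^{0,1}(k)$ be a primitive $\ell$th root of unity. By the norm residue theorem, $H^{**}(k)=(K^M_*(k)/\ell)[\tau]$, and
\begin{equation}\label{eq:BL}
H^{n,w}(Y)\cong H^n_\et(Y,\F)\qquad(n\leq w)
\end{equation}
for every presheaf $Y$ \cite{VBK}, \cite[Lemma 3.5]{HKO}.

\begin{lemma}\label{lem:descent}
Assume $\mu_\ell\subset k$ and $\cd_\ell k<\infty$, and let $T\in\Sm_k$. Suppose that $E\in\D(T)$ lies in the localizing subcategory generated by the Tate twists of motives of finite \'etale $T$-schemes. Then $T'\mapsto\map(M(T'),E[\tau^{-1}])$ satisfies \'etale hyperdescent on $\Sm_T$.
\end{lemma}

\begin{proof}
Motives of finite \'etale schemes are self-dual, so the claim holds for the generators by \eqref{eq:BL}. It is preserved by colimits, because \'etale hypercohomology commutes with colimits on schemes of finite type over a field of finite cohomological dimension.
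\end{proof}

\begin{lemma}\label{lem:conservative}
Let $E\in\D(k)$ be cellular with $\bar E=0$. Then $E$ is $n$-effective for all $n$. Moreover $E=0$ in each of the following cases:
\begin{enumerate}
\item $E$ has weights $\geq0$;
\item $\mu_\ell\subset k$, $\cd_\ell k<\infty$, and $E$ vanishes over an algebraic closure of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $E\simeq E_{\leq w}$ for every $w$, which gives the first claim and (1). In case (2), put $d=\cd_\ell k$. Then $K^M_j(k)/\ell=0$ for $j>d$, so $(E_{\leq w}/\tau)^{**}$ vanishes in weights above $w+d$. Hence $E/\tau=0$ and $E\simeq E[\tau^{-1}]$. By Lemma~\ref{lem:descent}, $E^{*,w}$ is the hypercohomology of an \'etale hypersheaf on $\Spec k$ with zero stalk.
\end{proof}

Now let $k$ be algebraically closed. Then $H^{**}(k)=\F[\tau]$, and $\bar E=(E/\tau)^{**}$ for cellular $E$. Since $\F[\tau]$ is a principal ideal domain, a finite module is a sum of cells and of cofibers of positive powers of $\tau$ between cells. Define the \emph{realization}
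\[
\re E=\map(\MM,E[\tau^{-1}]),
\]
a complex of $\F$-vector spaces. This functor preserves colimits and is lax symmetric monoidal. It is symmetric monoidal on cellular modules. By \eqref{eq:BL}, $\re C(Y)$ is the \'etale cochain algebra of $Y$. In particular $\re C(K_{p,q})\simeq C^*(K(\F,p);\F)$; compare \cite[\S3.3]{HKO}.

\subsection{Normed algebras and extended powers}\label{sub:norms}

We recall what we need from \cite[\S\S5, 7, 14, 16]{BH} and \cite{BEH1}. Tensor powers of cycles make $\MM$ a normed spectrum. The category $\NAlg$ of normed $\MM$-algebras is monadic over $\MM$-modules, and its pushouts are relative tensor products. Each $C(Y)$ is a normed $\MM$-algebra, naturally in $Y$.

Let $G$ be a finite group and $V$ a $k$-scheme. Put $\D^G(V)=\lim\D(V\times T)$, where the limit is over \'etale $G$-torsors $Y\to T$ with $T\in\Sm_k$. A smooth quasi-projective $G$-scheme $Z$ defines an object $M(Z)\in\D^G(k)$ through its twisted forms $(Z\times Y)/G$. The \emph{motivic homotopy orbits} of $E\in\D^G(V)$ are
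\[
E_{hG}=\colim_{Y\to T}\,(V\times T\to V)_\sharp E_{Y\to T}\in\D(V).
\]
For example, $\MM_{hG}=M(B_\et G)$. Orbits commute with colimits, external products, and the functors $f^*$ and $f_!$ in the variable $V$. For $H\subset G$ we have $(\Ind_H^GE)_{hG}\simeq E_{hH}$. If $[G:H]$ is prime to $\ell$, the transfer gives a section of $E_{hH}\to E_{hG}$. If $\pi$ is a $G$-torsor over a smooth scheme, then $(\pi_*\MM)_{hG}\simeq\MM$.

The norms of $E\in\D(k)$ along finite \'etale maps of degree $n$ form an object $E^{\otimes n}\in\D^{\Sigma_n}(k)$. For $E=M(Z)$ with $Z$ smooth and quasi-projective, this object is $M(Z^n)$. For $G\subset\Sigma_n$ put $D_G(E)=(E^{\otimes n})_{hG}$, and put $D_n=D_{\Sigma_n}$. These functors preserve sifted colimits and commute with essentially smooth base change. They satisfy
\begin{gather*}
\NSym=\bigoplus_nD_n,\qquad D_{G\times H}\simeq D_G\otimes D_H,\qquad D_{H\wr G}\simeq D_G\circ D_H,\\
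(E\oplus E')^{\otimes n}\simeq\bigoplus_{a+b=n}\Ind_{\Sigma_a\times\Sigma_b}^{\Sigma_n}(E^{\otimes a}\otimes E'^{\otimes b}).
\end{gather*}
The Thom isomorphism identifies $\cell{2w,w}^{\otimes n}$ with the constant object $\cell{2nw,nw}$.

\begin{lemma}\label{lem:realization}
Let $k$ be algebraically closed and $E\in\D^G(k)$. Then $\re(E_{hG})$ is the complex of ordinary homotopy orbits of $G$ acting on $\re E$. In particular, if $E\in\D(k)$ is cellular, then $\re\NSym(E)$ is the free $E_\infty$-$\F$-algebra on $\re E$.
\end{lemma}

\begin{proof}
The ordinary orbits are the colimit over the trivial torsors, that is, over $BG\to B_\et G$. The cofiber of the comparison map is thus $(E\otimes F)_{hG}$, where $F_{Y\to T}$ is the cofiber of the map from the ordinary $G$-orbits of $M(Y)$ to the unit of $\D(T)$. This cofiber vanishes on the \'etale cover $Y$. So $F[\tau^{-1}]=0$ by Lemma~\ref{lem:descent}.
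\end{proof}

Call a module \emph{split} if it is a retract of a sum of cells $\cell{n,w}$ with $n\geq2w$. For $\ell=2$, we write $\beta^\epsilon P^i$ for $\mathrm{Sq}^{2i+\epsilon}$.

\begin{lemma}\label{lem:split}
Assume $\mu_\ell\subset k$.
\begin{enumerate}
\item If $G$ is built from symmetric groups by products and wreath products, then $D_G$ preserves split modules and cellular modules.
\item Let $k$ be algebraically closed, $n\geq2w$, $\epsilon\in\{0,1\}$, and $2i+\epsilon\leq n$. The topological operation $\beta^\epsilon P^i$ is the realization of an element of $D_\ell(\cell{n,w})^{**}$ of weight $w+(\ell-1)\min(i,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_\ell\subset\Sigma_\ell$ be cyclic of order $\ell$. The Thom isomorphism and the computation of $B_\et\mu_\ell$ in \cite[\S6]{VRPO} give
\begin{equation}\label{eq:cyclic}
D_{C_\ell}(\cell{2w,w})\simeq\bigoplus_{j\geq0}\cell{2\ell w-j,\ \ell w-\lceil j/2\rceil}.
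\end{equation}
Let $c\geq0$. The simplicial $C_\ell$-set $(S^c)^{\wedge\ell}$ is obtained from its diagonal by attaching finitely many free cells. Dualizing gives, for every $m$, a cofiber sequence
\begin{equation}\label{eq:free}
F\longrightarrow D_{C_\ell}(\cell{m+c,w})\longrightarrow\Sigma^{-c}D_{C_\ell}(\cell{m,w}),
\end{equation}
where $F$ is a finite extension of cells of weight $\ell w$ and degree at least $\ell m$. This sequence exists over any $k$.

Take $m=2w$. By \eqref{eq:vanish}, the boundary map vanishes on the summands of \eqref{eq:cyclic} with $j>0$. So the middle term is the sum of these summands, shifted by $c$, and of cells of weight $\ell w$ and degree at least $2\ell w$. In particular it is split.

By the formula for $(E\oplus E')^{\otimes\ell}$, the functor $D_{C_\ell}$ preserves all split modules. A Sylow $\ell$-subgroup of $\Sigma_n$ is a product of iterated wreath products of $C_\ell$. The same therefore holds for $D_n$, by transfer, and then for $D_G$. Split modules generate the cellular ones under sifted colimits. This proves (1).

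By Lemma~\ref{lem:realization}, $D_{C_\ell}(\cell{n,w})$ has exactly one cell in each degree at most $\ell n$. Up to a unit, the cell of degree $n+2i(\ell-1)+\epsilon$ realizes to $\beta^\epsilon P^i$. Its weight is at most $\ell w$, which proves (2) for $i\geq w$, since we may multiply by $\tau$. For $i<w$ it is the summand with $j=2(w-i)(\ell-1)-\epsilon$, whose weight is $w+i(\ell-1)$.
\end{proof}

\subsection{The operation $P^0$}\label{sub:P0}

Let $q\geq1$ and work over the prime field. By \cite[\S6]{VRPO}, $M(B_\et\Sigma_\ell)$ is a sum of Tate motives dual to classes $d^j$ and $cd^j$, $j\geq0$, where $|d|=(2\ell-2,\ell-1)$ and $|c|=(2\ell-3,\ell-1)$. Under the Thom isomorphism, the summand dual to $d^q$ gives a map
\[
P^0\colon\cell{2q,q}\to D_\ell(\cell{2q,q}).
\]
Its realization spans the line $H_{2q(\ell-1)}(\Sigma_\ell;\F)$. We normalize it so that it realizes to the topological $P^0$.

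The diagonal of $S^1$ induces suspension maps $\Sigma D_\ell(\cell{p+1,q})\to D_\ell(\cell{p,q})$. By \eqref{eq:free} and transfer, they are bijective on homotopy in weights less than $\ell q$, and in particular in weight $q$. So $P^0$ extends uniquely to maps $\cell{p,q}\to D_\ell(\cell{p,q})$, for all $p$, that are compatible with suspension. They all realize to the topological $P^0$.

\section{Main results}\label{sec:main}

\subsection{The configuration modules}

By a \emph{model} we mean a pointed simplicial $k$-scheme that is degenerate above some level and whose terms have the form $V_+$, with $V$ smooth and quasi-projective. Models are closed under wedges, smash products and mapping cones. We represent $S^{p,q}$ by $(S^1)^{\wedge(p-q)}\wedge\cone(\{1\}_+\to(\Gm)_+)^{\wedge q}$.

\begin{definition}
Let $X$ be a model. Let $\Delta\subset X^{\wedge n}$ be the closed simplicial subscheme consisting of the base point and the tuples with at least $\ell$ equal entries. For each $\Sigma_n$-torsor over $T\in\Sm_k$, form the quotient of the presheaves on $\Sm_T$ represented by the twisted forms of $X^{\wedge n}$ and $\Delta$. Denote this family of quotients by $X^{\wedge n}/\Delta$, and put
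\[
J_n(X)=\tilde C(X^{\wedge n}/\Delta)_{h\Sigma_n},\qquad J(X)=\bigoplus_{n\geq0}J_n(X).
\]
\end{definition}

We will see in Lemma~\ref{lem:formal} that $\tilde M(X^{\wedge n}/\Delta)$ is a dualizable object of $\D^{\Sigma_n}(k)$, compatible with field extensions. The quotient maps induce $J_n(X)\to D_n(\tilde C(X))$. Put $K(X)=\Omega^\infty\tilde M(X)$, so that $K(S^{p,q})=K_{p,q}$. The dual of the counit $\tilde M(K(X))\to\tilde M(X)$ extends to the free normed algebra. We obtain a natural map
\[
\psi_X\colon J(X)\longrightarrow\NSym(\tilde C(X))\longrightarrow C(K(X)).
\]

\begin{theorem}\label{thm:key}
If $\mu_\ell\subset k$ and $X=S^{p,q}$ with $p\geq q\geq1$, then $\psi_X$ is an equivalence.
\end{theorem}

The proof occupies \S\ref{sec:key}. It uses the next two subsections, which do not depend on it.

\subsection{The range $p\geq2q$}

A sequence $I=(\epsilon_0,i_1,\epsilon_1,\dots,i_r,\epsilon_r)$ is \emph{admissible} if $\epsilon_t\in\{0,1\}$, $i_t\geq1$, and $i_{t+1}\geq\ell i_t+\epsilon_t$. Let $P^I=\beta^{\epsilon_r}P^{i_r}\cdots\beta^{\epsilon_1}P^{i_1}\beta^{\epsilon_0}$ be the corresponding topological operation. Put $i_0=0$ and
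\[
m_t=i_t-\ell i_{t-1}-\epsilon_{t-1},\qquad e(I)=\sum_t\epsilon_t+2\sum_tm_t.
\]
For a class $\iota$ of degree $p$, the condition $e(I)\leq p$ says that each factor $\beta^{\epsilon_t}P^{i_t}$ in $P^I\iota$ is applied to a class of degree at least $2i_t+\epsilon_t$.

Call a monomial \emph{reduced} if each exponent is less than $\ell$, and is at most $1$ on variables of odd degree. By the theorem of Cartan and Serre, the reduced monomials in the classes $P^I\iota$ with $e(I)\leq p$ form a basis of $H^*(K(\F,p);\F)$. Given $q$, define $w(I)=w_r$ by
\[
w_0=q,\qquad w_t=w_{t-1}+(\ell-1)\min(i_t,w_{t-1}).
\]
We claim no novelty for the following computation. Compare \cite{GW} and the computations described in \cite[\S\S1, 7]{BHop}.

\begin{proposition}\label{prop:basis}
Let $k$ be algebraically closed and $p\geq2q\geq2$. For $e(I)\leq p$ there is a unique class $z_I\in H^{*,w(I)}(K_{p,q})$ realizing to $P^I\iota$. The reduced monomials in the $z_I$ form an $\F[\tau]$-basis of $H^{**}(K_{p,q})$. The map $\NSym(\cell{p,q})^{**}\to H^{**}(K_{p,q})$ is surjective.
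\end{proposition}

\begin{proof}
By \cite[Theorem 3.2]{HKO}, $M(K_{p,q})$ is a sum of Tate motives. So $\tau$ acts injectively on its cohomology, and the groups $H^{n,w}(K_{p,q})$, $w\geq0$, form an exhaustive increasing filtration of the finite group $H^n(K(\F,p);\F)$. In particular there are finitely many Tate summands in each degree, and $H^{**}(K_{p,q})$ is a Hopf algebra that is free over $\F[\tau]$.

Repeated use of Lemma~\ref{lem:split}(2), reading the initial $\beta$ as $\beta P^0$, produces $z_I$ as a power operation. It remains to show that the reduced monomials are linearly independent modulo $\tau$.

The $z_I$ are primitive, because their realizations are. The $s$-fold reduced coproduct kills monomials of length less than $s$. It sends a reduced monomial of length $s$ to its symmetrization, in which the coefficients are units. So it suffices to prove that the $z_I$ themselves are independent modulo $\tau$.

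Let $\theta=\sum c_IP^I$ be nonzero and homogeneous, where each $I$ satisfies $e(I)\leq p$ and $w(I)=w$. We must show that $\theta\iota$ does not lie in filtration $w-1$. Attach to $I$ the Milnor monomial
\[
\omega(I)=\prod_{t=0}^r\tau_{r-t}^{\epsilon_t}\prod_{t=1}^r\xi_{r-t+1}^{m_t}.
\]
For $\ell=2$, we mean $\tau_j=\zeta_{j+1}$ and $\xi_j=\zeta_j^2$, where the $\zeta_j$ are Milnor's polynomial generators. The matrix $\langle P^I,\omega(I')\rangle$ is triangular with units on the diagonal \cite[Lemma 8 and Appendix 1]{Mil}. Hence some $I$ with $c_I\neq0$ has $\langle\theta,\omega(I)\rangle\neq0$.

List the subscripts of the factors of $\omega(I)$ as $j_1\geq\dots\geq j_\mu$, and put $j_h=0$ for $h>\mu$. Induction on $r$ shows that $\sum_{h\leq\mu}\ell^{j_h}=\ell i_r+\epsilon_r$. It also shows that appending $(i_r,\epsilon_r)$ multiplies by $\ell$ an initial segment of the sequence $(\ell^{j_h})_h$ whose sum was $i_r$. Therefore
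\[
w=w(I)=\sum_{h=1}^q\ell^{j_h}.
\]

For $1\leq h\leq\mu$, let $B_h$ be $B_\et\mu_\ell$ if $h\leq q$, and the constant space $B\Z/\ell$ otherwise. Its standard classes $u_h$ and $v_h$ have degrees $1$ and $2$. Both have weight $1$ in the first case and weight $0$ in the second. Put $y_h=u_h$ if the $h$th factor of $\omega(I)$ is a $\tau_j$, and $y_h=v_h$ if it is a $\xi_j$. Let $s$ be the fundamental class of
\[
S'=S^{p-e(I),\,\max(q-\mu,0)}.
\]
This sphere exists because $e(I)\leq\min(p,2\mu)$ and $p\geq2q$.

The class $y=y_1\cdots y_\mu s$ on $B_1\times\dots\times B_\mu\times S'$ has bidegree $(p,q)$. The cohomology of this product is free over $\F[\tau]$ on the usual monomials. By Milnor's coaction formulas, the coefficient of $s\prod_hv_h^{\ell^{j_h}}$ in $\theta y$ is $\pm\langle\theta,\omega(I)\rangle$. This monomial has weight $w$. So $\theta y$ is not in filtration $w-1$, and neither is $\theta\iota$.
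\end{proof}

There are finitely many basis elements of each weight. Those of weight at most $q$ are $1$, $\iota$ and $\beta\iota$. If $q$ is large compared with $I$, then $z_I$ is the value on $\iota$ of a motivic admissible monomial, by \cite[Lemma 3.9]{HKO}. This is where the basis of bistable operations appears among the unstable ones.

\subsection{Finiteness and loop spaces}

For a model $X$, put $\Sym^nX=X^{\wedge n}/\Sigma_n$, where the quotient is taken degreewise in schemes. Let $X=S^{p,q}$ with $p\geq q\geq1$. Voevodsky's symmetric power formula \cite[Introduction and \S3.2]{VEM}, restricted to smooth schemes by \cite[Theorem 3.1]{HKO}, reads
\begin{equation}\label{eq:Voevodsky}
M(K_{p,q})\simeq\bigoplus_{n\geq0}P_n,\qquad P_n=\tilde M\big(\Sym^n(X\vee\Sigma X)\big).
\end{equation}

\begin{lemma}\label{lem:finite}
For $n\geq1$, the module $P_n$ is finite and $e_n$-effective, where $e_n\geq q$ and $e_n\to\infty$. Consequently $C(K_{p,q})\simeq\bigoplus_nP_n^\vee$ is cellular and commutes with essentially smooth base change. Moreover $C(Y\times K_{p,q})\simeq C(Y)\otimes C(K_{p,q})$ for all $Y$.
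\end{lemma}

\begin{proof}
For $p\geq2q$, each $P_n$ is a compact summand of a sum of Tate motives. By Proposition~\ref{prop:basis}, each twist occurs finitely often in $\tilde M(K_{p,q})$, and all twists are at least $q$. This gives the first assertion in that range.

Now use descending induction on $p$, and let $P'_n$ denote the summands for $p+1$. The skeletal filtration in the suspension coordinate filters $P'_n$ with quotients
\[
\bigoplus\Sigma^rP_{n_1}\otimes\dots\otimes P_{n_r}\qquad(n_i\geq1,\ \textstyle\sum n_i=n).
\]
The term with $r=1$ is $\Sigma P_n$. By induction on $n$, $P_n$ lies in the thick subcategory generated by the products $P'_{n_1}\otimes\dots\otimes P'_{n_r}$ with $\sum n_i=n$. When $n$ is large, either $r$ or some $n_i$ is large. The first assertion follows.

There are no nonzero maps from a $1$-effective module to $\MM$. So a compact module has no nonzero maps to $C(Y)\otimes P_n^\vee$ for large $n$, over any essentially smooth base. Thus the product of these modules equals their sum, which proves the other assertions.
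\end{proof}

The next lemma is an Eilenberg--Moore theorem; see also \cite[\S2]{BHop}.

\begin{lemma}\label{lem:EM}
Let $p\geq q\geq1$, and let $Z$ be the fiber of a map of motivic spaces $Y\to K_{p+1,q}$. Then $C(Y)\otimes_{C(K_{p+1,q})}\MM\simeq C(Z)$.
\end{lemma}

\begin{proof}
The Nisnevich sheaf $K_{p+1,q}$ is connected, so it is the classifying space of $K_{p,q}$. Put $\Lambda=M(K_{p,q})$, with the Pontryagin product. Then $M(Y)\simeq M(Z)\otimes_\Lambda\MM$. The motive of the cobar construction $Y\times K_{p+1,q}^\bullet$ is the Amitsur complex of $M(Z)$ along $\Lambda\to\MM$.

The fiber of the map from $M(Z)$ to its $r$th partial totalization is $M(Z)\otimes_\Lambda\tilde\Lambda^{\otimes_\Lambda(r+1)}$, where $\tilde\Lambda$ is the augmentation ideal \cite[Proposition 2.14]{MNN}. By Lemma~\ref{lem:finite}, this fiber is $(r+1)$-effective. Hence the colimit of the duals of these fibers is zero, and $C(Z)\simeq|C(Y\times K_{p+1,q}^\bullet)|$. Now apply the K\"unneth formula of Lemma~\ref{lem:finite}.
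\end{proof}

Taking $Y$ to be a point, we see by descending induction that $\tilde C(K_{p,q})$ has just two cells of weight at most $q$, of bidegrees $(p,q)$ and $(p+1,q)$. Thus
\begin{equation}\label{eq:Hurewicz}
\tilde H^{p,q}(K_{p,q})=\F\iota,\qquad\tilde H^{p-1,q}(K_{p,q})=0\qquad(p\geq q\geq1).
\end{equation}

\subsection{The relation $P^0=1$}

Let $p\geq q\geq1$, $x=\cell{p,q}$, and $N=\NSym(x)$. Let $f$ be the normed endomorphism of $N$ that restricts to $1-P^0$ on $x$. By \eqref{eq:Hurewicz}, $P^0\iota$ is a multiple of $\iota$. Realization over an algebraic closure shows that $P^0\iota=\iota$. Again by \eqref{eq:Hurewicz}, the pointed homotopy between the two is unique up to homotopy. This defines the square \eqref{eq:square}, and so a map
\[
\phi\colon B_{p,q}=N\otimes_{f,N}\MM\longrightarrow C(K_{p,q}).
\]

\begin{lemma}\label{lem:Hopf}
Let $H=\bigoplus_{n\geq0}H_n$ be a connected graded Hopf algebra over a field, or over a graded field. Let $f$ be an endomorphism of the underlying Hopf algebra such that $f(h)-h\in\bigoplus_{m>n}H_m$ for $h\in H_n$. Then $f$ is injective, and $H$ is free over $f(H)$.
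\end{lemma}

\begin{proof}
Injectivity follows by looking at lowest terms. The highest terms of the elements of $f(H)$ span a graded Hopf subalgebra, over which $H$ is free \cite[Theorem 4.4]{MM}. By induction on the highest term, a homogeneous basis over this subalgebra is also a basis over $f(H)$.
\end{proof}

\begin{proposition}\label{prop:relation}
If $k$ is algebraically closed and $p\geq q\geq1$, then $\phi$ is an equivalence.
\end{proposition}

\begin{proof}
The functor $A\mapsto\MM\otimes_A\MM$ is the suspension of augmented normed algebras. It preserves pushouts and takes $\NSym(E)$ to $\NSym(\Sigma E)$. By \S\ref{sub:P0} and Lemma~\ref{lem:EM}, it takes the map $\phi$ for $p+1$ to the map $\phi$ for $p$. So we may assume $p\geq2q$. Write $B=B_{p,q}$.

By Lemma~\ref{lem:split}, $N$ is split. The diagonal $x\to x\oplus x$ makes it a Hopf algebra. The class $P^0$ is primitive, since this can be checked after realization. Hence $f$ respects the coproduct. It is also the identity modulo terms of higher arity. By Lemma~\ref{lem:Hopf}, $\bar N$ is free over itself via $f$, and so $\bar B=\bar N\otimes_{f,\bar N}\F$.

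It follows that the composite $N^{**}\to\bar N\to\bar B$ is surjective. Hence $B^{**}\to(B/\tau)^{**}$ is surjective, which means that $\tau$ acts injectively on $B^{**}$.

Mandell's theorem \cite[Theorem 6.2]{Man} identifies the cochains of $K(\F,p)$ with the pushout, along $1-P^0$ and the augmentation, of the free $E_\infty$-algebra on a class of degree $p$. It is stated over $\bar\F$ and holds over $\F$ by faithful flatness. By Lemma~\ref{lem:realization}, it says that $\re\phi$ is an equivalence. So $\phi$ is injective on homotopy groups. It is surjective on homotopy groups by Proposition~\ref{prop:basis}. Both sides are cellular, so $\phi$ is an equivalence.
\end{proof}

\subsection{Proof of the main theorem}\label{sub:main}

Assume first that $p\geq q$. The scheme $S$ is essentially smooth over a prime field $k_0$. By \S\ref{sub:norms} and Lemma~\ref{lem:finite}, the maps in Theorem~\ref{thm:main} are pulled back from $k_0$. Put $k=k_0(\mu_\ell)$. Since $[k:k_0]$ is prime to $\ell$, transfer gives
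\begin{equation}\label{eq:Galois}
[E,E']\cong[E_k,E'_k]^{\mathrm{Gal}(k/k_0)}\qquad(E,E'\in\D(k_0)).
\end{equation}
In particular base change to $k$ is conservative, and (1) follows from Theorem~\ref{thm:key}.

For (2), let $E$ be the cofiber of $\phi$ over $k_0$. The module $E_k$ is cellular by Lemmas~\ref{lem:split} and~\ref{lem:finite}. It vanishes over an algebraic closure by Proposition~\ref{prop:relation}. If $\ell$ is odd or $k_0$ is finite, then $\cd_\ell k<\infty$, and $E=0$ by Lemma~\ref{lem:conservative}.

Otherwise $\ell=2$ and $k=k_0=\mathbf Q$. The same lemma shows that $E$ is $n$-effective for all $n$, and this persists over $S$. Suppose that no residue field of $S$ is formally real. Each residue field then contains a finitely generated subfield that is not formally real. Such a field has finite $2$-cohomological dimension, so $E$ vanishes over it. Pullback to the points of $S$ is conservative, and hence $E_S=0$.

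Now let $p<q$, and let $\chi$ be the Artin motive attached to $\mu_\ell^{\otimes(p-q)}$. Multiplication gives a map $\chi^{-1}\otimes\Sigma^{p,p}\MM\to\Sigma^{p,q}\MM$. Over $k$ it becomes $\tau^{q-p}$. By \eqref{eq:BL} and \eqref{eq:Galois}, it is an equivalence on $\Omega^\infty$. This gives a fundamental class $x=\chi\otimes\cell{p,p}\to C(K_{p,q})$, which over $k$ is the fundamental class of $K_{p,p}$.

A scalar $\lambda\in\F^\times$ acts on $D_n$ by $\lambda^n$. So \eqref{eq:Galois} gives $D_n(x)\simeq\chi^{\otimes n}\otimes D_n(\cell{p,p})$. We define $J_n\to D_n(x)$ and $P^0\colon x\to D_\ell(x)$ by twisting, using $\chi^{\otimes\ell}\simeq\chi$ for the latter. The relation $P^0\iota=\iota$ and the uniqueness of its homotopy descend by \eqref{eq:Galois}. Over $k$, the resulting maps are those for the bidegree $(p,p)$. Both assertions follow, since base change to $k$ is conservative and $k=k_0$ when $\ell=2$.\qed

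\section{Proof of the configuration theorem}\label{sec:key}

We now prove Theorem~\ref{thm:key}. In this section $\mu_\ell\subset k$.

\subsection{Formal properties}

Let $\Pi_n$ be the poset of partitions of $\{1,\dots,n\}$ that have a block with at least $\ell$ elements. For a partition $\lambda$, let $X^{\wedge\lambda}\subset X^{\wedge n}$ be the corresponding diagonal. It is the smash power of $X$ indexed by the blocks of $\lambda$. Using the Bousfield--Kan formula, put
\[
X^{[n]}=\cone\Big(\hocolim_{\lambda\in\Pi_n}X^{\wedge\lambda}\to X^{\wedge n}\Big).
\]
This is a model with an action of $\Sigma_n$. Write $\tilde J=\bigoplus_{n\geq1}J_n$.

\begin{lemma}\label{lem:formal}
Let $X$ and $X'$ be models.
\begin{enumerate}
\item $\tilde M(X^{[n]})\simeq\tilde M(X^{\wedge n}/\Delta)$. This is a dualizable object of $\D^{\Sigma_n}(k)$, and it is invariant under motivic equivalences of models.
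\item $J(X\vee X')\simeq J(X)\otimes J(X')$, compatibly with the same formula for $\NSym$.
\item $J_n(\Sigma X)$ is the totalization of $J_n(X\wedge S^1_\bullet)$. Its $r$th normalized term is the part of $\tilde J(X)^{\otimes r}$ of arity $n$, which vanishes for $r>n$.
\item $J_n(S^{2q,q})$ is cellular.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a section, other than the base point, of a twisted form of a term of $X^{\wedge n}$ over a connected smooth scheme. On a component of the torsor, equality of coordinates defines a partition $\lambda_0$ that is invariant under monodromy. This component is irreducible, so the section lies in $\Delta$ exactly when $\lambda_0\in\Pi_n$.

The fiber of the homotopy colimit over this section is the nerve of the poset of invariant elements of $\Pi_n$ refining $\lambda_0$. It is contractible if $\lambda_0\in\Pi_n$, and empty otherwise. This proves the equivalence in (1).

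The skeletal filtration of the nerve of $\Pi_n$ gives a finite filtration of $\tilde M(X^{[n]})$. Its quotients are $\tilde M(X)^{\otimes n}$ and sums of suspensions of objects $\Ind_G^{\Sigma_n}\tilde M(X)^{\otimes\lambda}$. Here $G$ is the stabilizer of a chain of partitions, and $\lambda$ is the coarsest member of the chain. This proves the rest of (1). Such a group $G$ is built from symmetric groups by products and wreath products. For $X=S^{2q,q}$, the Thom isomorphism shows that $J_n(X)$ is built from bigraded suspensions of the modules $D_G(\MM)$. So (4) follows from Lemma~\ref{lem:split}.

Assertion (2) follows from the decomposition
\[
(X\vee X')^{\wedge n}/\Delta\cong\bigvee_{a+b=n}\Ind_{\Sigma_a\times\Sigma_b}^{\Sigma_n}\big(X^{\wedge a}/\Delta\wedge X'^{\wedge b}/\Delta\big).
\]
Since $X\wedge S^1_r$ is a wedge of $r$ copies of $X$, this decomposition also identifies the normalized terms in (3), before taking orbits. The totalization is therefore finite and commutes with orbits.
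\end{proof}

\subsection{Realization}

\begin{proposition}\label{prop:top}
If $k$ is algebraically closed and $X=S^{p,q}$, then $\re\psi_X$ is an equivalence.
\end{proposition}

\begin{proof}
Let $\mathfrak a=\re\tilde C(X)$, a nonunital $E_\infty$-algebra. By Lemmas~\ref{lem:realization} and~\ref{lem:formal},
\[
\re J_n(X)\simeq\operatorname{fib}\Big(\mathfrak a^{\otimes n}\to\lim_{\lambda\in\Pi_n}\mathfrak a^{\otimes\lambda}\Big)_{h\Sigma_n},
\]
where the orbits are the ordinary ones and the maps are multiplications. Thus the map from $\re J(X)$ to the free $E_\infty$-algebra on $\mathfrak a$ depends only on the algebra $\mathfrak a$.

The maps $\Gm\to B_\et\mu_{\ell^r}\leftarrow S^1$ become equivalences on mod $\ell$ \'etale cochains after passing to the colimit over $r$. Taking smash products gives $\mathfrak a\simeq\tilde C^*(S^p;\F)$. The map from the free algebra to $C^*(K(\F,p);\F)$ sends a generator to a fundamental class. So it is enough to prove that the analogous natural map
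\[
\bigoplus_n\tilde C^*(L^{\wedge n}/\Delta;\F)_{h\Sigma_n}\longrightarrow C^*(\tilde\F[L];\F)
\]
is an equivalence for every finite pointed simplicial set $L$. Here $\tilde\F[L]$ is the reduced free simplicial vector space on $L$.

Suppose $L=\{1,\dots,m\}_+$. Away from the base point, the stabilizers in $L^{\wedge n}/\Delta$ have order prime to $\ell$. So the source is concentrated in degree zero. It has a basis of monomials $t_1^{a_1}\cdots t_m^{a_m}$ with all $a_i<\ell$. The map sends each monomial to the function it defines on $\F^m$, and is therefore bijective.

The general case follows by totalizing over the simplicial degrees of $L$. For each $n$ this totalization is finite, so it commutes with orbits. It commutes with the sum over $n$ because its terms are vector spaces in degree zero.
\end{proof}

\subsection{Counting cells}

Call a pointed simplicial set with a continuous Galois action \emph{equivariantly contractible} if the fixed points of every open subgroup are contractible.

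\begin{lemma}\label{lem:fibers}
Let $W\to T$ be a proper map of $k$-schemes of finite type, and let $j\colon W'\to W$ be an open immersion. Let $Z$ be a simplicial object in finite $W$-schemes with a disjoint base point, degenerate above some level. Suppose that $Z$ restricts to the constant object $W'_+$ over $W'$, and that its geometric fibers at the other points are equivariantly contractible. Then there is a canonical equivalence $C_c(W')\simeq\tilde C(Z)$ in $\D(T)$.
\end{lemma}

\begin{proof}
Let $F\in\D(W)$ be the reduced cochains of $Z$ relative to $W$. It is a finite limit of direct images along finite maps, so its formation commutes with base change. We have $j^*F\simeq\MM$.

Consider the perfect closure of a point outside $W'$. There the reduced fiber of $Z$ is a simplicial finite \'etale scheme. Its sections over any connected smooth scheme are contractible, so $F$ vanishes at this point. Hence $j_!\MM\to F$ is an equivalence. Now push forward to $T$.
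\end{proof}

For the rest of this subsection, let $X=\cone(\{\infty\}_+\to\PP^1_+)^{\wedge q}$. It is joined to $S^{2q,q}$ by the usual zigzag of motivic equivalences of models. The terms of $X$ are finite over $V=(\PP^1)^q$. The fiber $L_v$ over a geometric point $v$ is $S^0$ if $v\in\A^q$. Otherwise it is a positive smash power of the pointed interval, which has a canonical simplicial contraction.

Let $U_n\subset(\A^q)^n$ be the open subscheme of tuples in which no $\ell$ entries coincide.

\begin{proposition}\label{prop:compact}
There is an equivalence $J_n(X)\simeq C_c(U_n/\Sigma_n)$. In particular, $J_n(X)$ is finite.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:fibers} to the twisted forms of $X^{[n]}$ over those of $V^n$. If some coordinate $v_i$ of a point lies outside $\A^q$, the contractions of the corresponding $L_{v_i}$ contract the fiber equivariantly. If all coordinates lie in $\A^q$, let $\lambda_0$ be the partition given by their equalities. The fiber is then the unreduced suspension of the nerve of the elements of $\Pi_n$ refining $\lambda_0$. Outside $U_n$, this poset has the Galois-fixed extremal element $\lambda_0$. Over $U_n$ it is empty. We conclude that $J_n(X)\simeq C_c(U_n)_{h\Sigma_n}$.

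Put $G=\Sigma_n$, and let $P$ be a Sylow $\ell$-subgroup. It acts freely on $U_n$. Let $\pi\colon U_n\to U_n/G$ and $\pi'\colon U_n/P\to U_n/G$ be the quotient maps. Consider the composite
\[
\MM\longrightarrow\pi'_*\MM\simeq(\pi_*\MM)_{hP}\longrightarrow(\pi_*\MM)_{hG}
\]
in $\D(U_n/G)$. At a geometric point with stabilizer $H$, the target is $M(B_\et H)\simeq\MM$, because $\ell$ does not divide $|H|$. There the composite is multiplication by
\[
|P\backslash G/H|=[G:P]/|H|,
\]
which is a unit.

Over the perfect closure of any point, both ends are summands of motives of finite \'etale schemes. Such summands form a full subcategory of Galois representations, so the composite is an equivalence there as well. It is therefore an equivalence. Orbits commute with direct image with compact support, which gives the stated formula. Finiteness follows from this formula and Lemma~\ref{lem:formal}(4).
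\end{proof}

\begin{proposition}\label{prop:bound}
In each bidegree, $\dim\overline{J(X)}\leq\dim\overline{C(K_{2q,q})}$.
\end{proposition}

\begin{proof}
Put $\Sym X=\bigvee_a\Sym^aX$. It is a monoid under addition of zero-cycles. Let it act on itself by $D\cdot D'=D+\ell D'$, and on $S^0$ by the augmentation. Form the two-sided bar construction $B(\Sym X,\Sym X,S^0)$ and take its diagonal simplicial object.

Let $Z_n$ be the part consisting of the tuples $(D_0,\dots,D_r)$ for which
\[
D=D_0+\ell(D_1+\dots+D_r)
\]
has degree $n$. Sending a tuple to the image of $D$ in $V^n/\Sigma_n$ makes $Z_n$ finite over $V^n/\Sigma_n$. Over $U_n/\Sigma_n$ we must have $D_1=\dots=D_r=0$, so $Z_n$ is the constant object there.

If a cycle $D$ on $V$ contains a point $v\notin\A^q$, the contractions of the $L_v$ again contract its fiber equivariantly. Otherwise write $D=\ell D^*+D'$, where $D'$ is effective with all multiplicities less than $\ell$. Let $Q$ be the poset of effective cycles bounded by $D^*$. The partial sums $D_{i+1}+\dots+D_r$ identify the fiber with the quotient of the nerve of $Q$ by the nerve of $Q\smallsetminus\{0\}$. If $D^*\neq0$, both posets have the Galois-fixed maximum $D^*$. So the fiber is equivariantly contractible.

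By Lemma~\ref{lem:fibers} and Proposition~\ref{prop:compact}, we get $J_n(X)\simeq\tilde C(Z_n)$. Filter $Z_n$ by the degree of $D_0$. Since $B(S^0,\Sym X,S^0)=\Sym(\Sigma X)$, the quotients are
\[
\Sym^aX\wedge\Sym^b(\Sigma X),\qquad a+\ell b=n.
\]
As $n$ varies, each pair $(a,b)$ occurs once. By \eqref{eq:Voevodsky} and Lemma~\ref{lem:finite}, the reduced cochains of these quotients are finite modules whose sum is $C(K_{2q,q})$. The inequality follows because $E\mapsto\bar E$ is homological.
\end{proof}

\subsection{End of the proof}

First let $X=S^{2q,q}$ and let $k$ be algebraically closed. Write $J=J(X)$ and $A=C(K_{2q,q})$. Each $J_n(X)$ is finite, so $J$ is a sum of cells and of cofibers of positive powers of $\tau$. For each degree $m$, Propositions~\ref{prop:bound} and~\ref{prop:basis} give
\[
\dim H^m(\re J)\leq\sum_w\dim\bar J^{m,w}\leq\sum_w\dim\bar A^{m,w}=\dim H^m(\re A).
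\]
The outer terms are finite, and they are equal by Proposition~\ref{prop:top}. Hence no cofibers of powers of $\tau$ occur in $J$, and $J$ and $A$ have the same number of cells in each bidegree.

The map $J^{m,w}\to A^{m,w}$ is therefore injective, since it is so after inverting $\tau$. Its source and target have the same finite dimension. Thus $\psi_X$ is an equivalence.

For general $k$, it follows that $\bar\psi_X$ is an isomorphism. It also follows that the finite modules $J_n(X)$, $n\geq1$, have weights $\geq1$. By Lemma~\ref{lem:conservative}(1), $\psi_X$ is an equivalence for $X=S^{2q,q}$.

It remains to change $p$. Let $X=S^{p,q}$ with $p\geq q$. By Lemma~\ref{lem:formal}(3) and induction on $n$, the modules $J_n(X)$, $n\geq1$, are all finite of weights $\geq1$ if and only if the same holds for $\Sigma X$. So this holds for every $p\geq q$.

Since $K(\Sigma X)=|K(X)^\bullet|$, naturality gives a map from the totalization tower of $J(\Sigma X)$ to that of $C(K(\Sigma X))$. By Lemmas~\ref{lem:formal} and~\ref{lem:finite}, the map on the $r$th layers is $\Sigma^{-r}\tilde\psi_X^{\otimes r}$, where $\tilde\psi_X\colon\tilde J(X)\to\tilde C(K(X))$. On both sides, the fiber of the map to the $r$th stage has weights $\geq r+1$. So only the layers with $r\leq w$ contribute in weight $w$.

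Suppose that $\bar\psi_X$ is an isomorphism in weights less than $w$. In weight $w$, the maps on the layers with $r\geq2$ are then isomorphisms. Therefore $\bar\psi_X$ is an isomorphism in weight $w$ if and only if $\bar\psi_{\Sigma X}$ is. By induction on $w$ and Lemma~\ref{lem:conservative}(1), $\psi_X$ is an equivalence if and only if $\psi_{\Sigma X}$ is. The case $p=2q$ now gives Theorem~\ref{thm:key} for all $p\geq q$.\qed

\section{Applications}\label{sec:app}

\subsection{Recovering maps from cochains}

Let $\bar\F$ be an algebraic closure of $\F$. The norms of \cite[\S14]{BH} are obtained by \'etale descent from tensor powers of cycles, and the construction applies equally with coefficients in $\bar\F$. So the cochains $C(Y;\bar\F)$ form a normed $\MM$-algebra. A norm of degree $n$ sends a constant $\lambda\in\bar\F$ to $\lambda^n$. The following theorem is a motivic analog of the embedding theorem of \cite{Man}, and we deduce it from the presentation by Mandell's argument.

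\begin{theorem}
Let $X_0$ be a point. For $1\leq i\leq r$, let $X_i$ be the fiber of a map of motivic spaces $X_{i-1}\to K_{p_i+1,q_i}$ over $k$, where $p_i\geq q_i\geq1$. Then
\[
\Map(Y,X_r)\longrightarrow\Map_{\NAlg}\big(C(X_r),C(Y;\bar\F)\big)
\]
is an equivalence for every motivic space $Y$. The field $k$ may be formally real.
\end{theorem}

\begin{proof}
Both sides take colimits in $Y$ to limits, so we may assume $Y\in\Sm_k$. By Lemma~\ref{lem:EM} and induction on $r$, it suffices to treat $X_r=K_{p,q}$ with $p\geq q\geq1$.

We claim that $C(K_{p,q})$ may be replaced by $B_{p,q}$. By Theorem~\ref{thm:main}(2), only the case $\ell=2$ needs proof. Compare the monadic resolutions of the two algebras. By Lemma~\ref{lem:split} and Proposition~\ref{prop:relation}, each iterate $\NSym^{\circ j}(\phi)$ is a map of cellular modules that becomes an equivalence over an algebraic closure. Its cofiber is $1$-effective by Lemma~\ref{lem:conservative}, and so has no nonzero maps to any shift of $C(Y;\bar\F)$. This proves the claim.

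The target is now the fiber of $1-P^0$ acting on $\Map(\cell{p,q},C(Y;\bar\F))$. The homotopy groups of this space are $H^{p-i,q}(Y)\otimes\bar\F$. The map $P^0$ is a loop map by \S\ref{sub:P0}. It fixes the classes with coefficients in $\F$, and it satisfies $P^0(\lambda y)=\lambda^\ell P^0(y)$. So it acts as $1\otimes\mathrm{Frob}$. Hence $1-P^0$ is surjective on each homotopy group, with kernel $H^{p-i,q}(Y)=\pi_i\Map(Y,K_{p,q})$.
\end{proof}

\subsection{Necessity of the hypotheses}

\begin{proposition}\label{prop:real}
For $S=\Spec\mathbf R$, $\ell=2$, and $p=2q\geq2$, the square \eqref{eq:square} is not a pushout.
\end{proposition}

\begin{proof}
We have $H^{**}(\mathbf R)=\F[\tau,\rho]$. For a normed $\MM$-algebra $A$, a class $y\in A^{2w,w}$ has a total square
\[
P(y)\in A^{**}(B_\et\Sigma_2)=A^{**}[[v]][u]/(u^2-\tau v-\rho u).
\]
The map $P$ is multiplicative. It is also additive, because the cross term is the transfer of a restricted class along a double cover. The class $P^0y$ is the coefficient of $v^w$. Let $Qy\in A^{2w-1,w-1}$ be the coefficient of $uv^w$.

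The reduced cohomology of $K_{2q,q}$ vanishes in weights less than $q$, so $Q\iota=0$. It therefore suffices to find $A$ and $y\in A^{2q,q}$ with $P^0y=y$ and $Qy\neq0$. The fundamental class $s$ of $S^{2q,q}$ satisfies $P(s)=sv^q$. Passing to the $A$-valued cochains of this sphere and multiplying by $s$, we see that it suffices to find such a pair with $y$ of bidegree $(0,0)$.

Let $N=\NSym(\MM)$, with generator $y$. Let $g$ and $f$ be the normed endomorphisms with $g(y)=P^0y=y^2$ and $f(y)=y+y^2$. Take $A=N\otimes_{f,N}\MM$. By Lemma~\ref{lem:split}, $N^{**}$ is projective over $\F[\tau,\rho]$. It therefore embeds in $H=N^{**}[\tau^{-1},\rho^{-1}]$, a Hopf algebra over the bigraded field $\F[\tau^{\pm1},\rho^{\pm1}]$.

The class $a=Qy$ is primitive. Modulo $v$ we have $P(y)=y^2+au$ and $u^2=\rho u$. Thus
\[
g^n(a)=Q(y^{2^n})=\rho^{2^n-1}a^{2^n}.
\]
This is nonzero for every $n$, because $a$ realizes to the generator of $H_1(\Sigma_2;\F)$ in the polynomial algebra $\bigoplus_mH_*(\Sigma_m;\F)$.

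By Lemma~\ref{lem:Hopf}, $H$ is free over $f(H)$, and $A^{**}[\tau^{-1},\rho^{-1}]$ is the quotient Hopf algebra. By faithful flatness, a primitive element that vanishes in this quotient lies in $f(H)$. So if $a$ vanished in $A$, we would have $a=f(b)=b+g(b)$ for a primitive $b\in H$. Since $g$ doubles arity, the component of $b$ of arity $2^{n+1}$ would be $g^n(a)$ for every $n$. This is impossible, because $b$ has finitely many nonzero components.
\end{proof}

\begin{remark}\label{rem:char}
Over a perfect field of characteristic $\ell$, the free normed $\MM$-algebra on $\cell{2q,q}$ is a polynomial algebra on one generator; see \cite[\S1]{BHop}. It has no nonzero element of bidegree $(2q+1,q)$. So the Bockstein is not a power operation, and Theorem~\ref{thm:main} fails when $\ell$ is the characteristic.
\end{remark}

\end{document}
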